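\documentclass{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\ch}{\mathrm{char}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ov}{\overline}

\title{On Fr\"oberg's conjecture for forms of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a polynomial ring in $n$ variables over a field of characteristic 0, and let $I\subseteq S$ be generated by $r$ general forms of degree $d$.
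For every fixed $n$ and $r$, we prove that the Hilbert function of $S/I$ takes the value predicted by Fr\"oberg's Conjecture in all but $O(\log d)$ degrees.
The same holds for forms of different degrees whose ratios are close to 1.
This determines the regularity of $S/I$ up to $O(\log d)$, and its Betti table up to $O(\log d)$ rows.
\end{abstract}

\maketitle

\section{Introduction}

Macaulay's theorem \cite{M27} describes how slowly a homogeneous ideal of $S=\Bbbk[x_1,\ldots,x_n]$ can grow.
For ideals containing a regular sequence of given degrees, the corresponding bounds on Hilbert functions and Betti numbers are the subject of the Eisenbud-Green-Harris Conjecture \cite{EGH93} and the Lex-plus-powers Conjecture.
For rapidly increasing degrees, the first was proved by Caviglia and Maclagan \cite{CM08} and the second, in characteristic 0, by Caviglia and Sammartano \cite{CS18}.
Proofs of both for all degrees in characteristic 0 have recently appeared in \cite{O26a,O26b}.

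This leaves the opposite extremal problem: how fast can an ideal with generators of given degrees $d_1,\ldots,d_r$ grow?
By semicontinuity, the fastest growth is attained by general forms.
They are a regular sequence if $r\leq n$, so assume $r>n$ and set
\begin{equation}\label{EqSeries}
\sum_{j\geq 0}\varphi(j)t^j=\frac{\prod_{k=1}^r(1-t^{d_k})}{(1-t)^n},
\qquad
D=\min\{j\geq 0 : \varphi(j)\leq 0\}.
\end{equation}
In 1985 Fr\"oberg \cite{F85} proposed the following answer.

\begin{conj}[Fr\"oberg]\label{ConjectureFroberg}
Let $I\subseteq S$ be generated by general forms of degrees $d_1,\ldots,d_r$.
Then $\HF(S/I;j)=\varphi(j)$ for $j<D$, and $\HF(S/I;j)=0$ for $j\geq D$.
\end{conj}

The conjecture holds for $n\leq 2$ \cite{F85}, for $n=3$ by a theorem of Anick \cite{An86}, and for $r=n+1$ in characteristic 0 by a theorem of Stanley \cite{S80}.
For forms of a single degree $d$ in any number of variables, Hochster and Laksov \cite{HL87} proved it in degree $d+1$.
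Their result was extended in \cite{Au95,MM03,N17}, and recently by Boij, Dannetun, and Lundqvist \cite{BDL26}.
These extensions concern either degrees below $2d$, where there are no Koszul relations, or a number of generators that grows with $d$.
For fixed $n\geq 4$ and $r\geq n+2$, as far as we know, not even the leading term in $d$ of the length or of the regularity of $S/I$ has been determined in general.

We prove that, for all $n$ and $r$, the conjecture holds exactly outside a window of logarithmic length:

\begin{mainthm}
Assume that $\ch(\Bbbk)=0$.
For all $r>n$ there are constants $\varepsilon,C>0$ with the following property.
If $I\subseteq S$ is generated by general forms of degrees $2\leq d_1\leq\cdots\leq d_r\leq(1+\varepsilon)d_1$, then
$$
\HF(S/I;j)=
\begin{cases}
\varphi(j)&\mbox{for } j<D-C\log d_1,\\
0&\mbox{for } j>D+C\log d_1.
\end{cases}
$$
\end{mainthm}

Here $D-d_1$ grows linearly with $d_1$.
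The theorem gives the regularity of $S/I$ up to $O(\log d_1)$, the two leading orders of its length, and all but $O(\log d_1)$ rows of its Betti table.
Along the way we locate, asymptotically, every Koszul homology module of the forms (Theorem \ref{TheoremKoszul}).
We do not prove the full conjecture: the degrees inside the window remain open, as do generators of widely different degrees, and the statement is empty when $d_1$ is small compared to $r$.

Section \ref{SectionPreliminaries} contains the notation and some numerical lemmas.
The Main Theorem is proved in Section \ref{SectionProof} by alternating two steps.
First, an induction on $n$ shows that if the Koszul homology of $r$ forms lives in the expected degrees, then it satisfies a growth inequality of Macaulay type (Proposition \ref{PropositionGrowth}).
As in \cite{CS18}, this rests on decomposing along the powers of a general linear form in characteristic 0.
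Second, differentiating with respect to the coefficients of one more form converts the growth inequality into a statement of maximal rank (Lemma \ref{LemmaChain}), which locates the homology of $r+1$ forms.
Section \ref{SectionExamples} gives consequences and examples.
The results of \cite{O26a,O26b} are not used.

\section{Preliminaries}\label{SectionPreliminaries}

All fields have characteristic 0, and an interval $[a,b]$ is a set of integers.
For a graded $S$-module $M$ we write $[M]_j$ for its component of degree $j$, and $M^\vee$ for its graded $\Bbbk$-dual.
We abbreviate $[S]_h$ to $S_h$.
If $U\subseteq[M]_j$ is a subspace, then $S_hU\subseteq [M]_{j+h}$ is the span of the products of $U$ with forms of degree $h$.

Forms are \textbf{generic} if all their coefficients, taken together, are algebraically independent over $\mathbb{Q}$.
Fix degrees $d=d_1\leq d_2\leq\cdots$.
For $1\leq n\leq r$, let $H_i$ be the $i$-th Koszul homology module of generic forms $f_1,\ldots,f_r\in S$ of degrees $d_1,\ldots,d_r$.
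Its Hilbert function depends neither on the field nor on the forms.
General forms over any field of characteristic 0 give the same Hilbert functions, since these are determined by the ranks of finitely many matrices.
We have $\sum_i(-1)^i\dim[H_i]_j=\varphi(j)$, with $\varphi$ as in \eqref{EqSeries}.

Throughout, a bar marks an object attached to $(n-1,r)$, and a prime marks an object attached to $(n,r+1)$.
Let $\ell=t_1x_1+\cdots+t_nx_n$, where the $t_k$ are indeterminates adjoined to $\Bbbk$.
The images of $f_1,\ldots,f_r$ in $\ov S=S/(\ell)$ are generic forms in $x_1,\ldots,x_{n-1}$.
Indeed, each of their coefficients is the corresponding coefficient of some $f_k$, plus a $\mathbb{Q}(t_1,\ldots,t_n)$-linear combination of coefficients of monomials involving $x_n$.
Thus these images may be used to compute $\ov H_i$.

\begin{prop}\label{PropositionKoszul}
Let $1\leq n\leq r$ and $\sigma=\sum_{k=1}^r(d_k-d)$.
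\begin{enumerate}
\item The module $H_i$ has finite length, it vanishes unless $0\leq i\leq r-n$, and $H_i^\vee\cong H_{r-n-i}(rd-n+\sigma)$.
\item If $n\geq 2$, there are exact sequences
$$
H_{i+1}\longrightarrow \ov H_{i+1}\longrightarrow H_i(-1)\xrightarrow{\ \ell\ }H_i\longrightarrow \ov H_i.
$$
\item For $f=f_{r+1}$ there are exact sequences
$$
0\longrightarrow H_i/fH_i\longrightarrow H_i'\longrightarrow(0:_{H_{i-1}}f)(-d_{r+1})\longrightarrow 0.
$$
\item If $n=1$, then $H_i$ is a direct sum of copies of $\Bbbk[x_1]/(x_1^d)$ generated in degrees belonging to $[id,id+\sigma]$.
\end{enumerate}
\end{prop}

\noindent
These are standard properties of Koszul complexes, see \cite[Section 1.6]{BH93}.
For (1) and (4), note that $H_i$ is the Koszul homology of $f_{n+1},\ldots,f_r$ over the Artinian Gorenstein ring $S/(f_1,\ldots,f_n)$.

We compare the modules $H_i$ with the Euler characteristic for equal degrees.
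Define $\chi, P:\mathbb{Z}\rightarrow\mathbb{Z}$ by
$$
\sum_j\chi(j)t^j=\frac{(1-t^d)^r}{(1-t)^n},\qquad P(j)=|\chi(j)|.
$$
The series is a polynomial of degree $rd-n$, and
\begin{equation}\label{EqDifferences}
\ov\chi(j)=\chi(j)-\chi(j-1),\qquad \chi'(j)=\chi(j)-\chi(j-d).
\end{equation}

\begin{lemma}\label{LemmaIntervals}
For $1\leq n\leq r$ there are nonempty intervals $L_i=[a_i,b_i]$, $0\leq i\leq r-n$, with $a_0=0$ and $b_{i-1}<a_i\leq b_{i-1}+2$, such that $(-1)^i\chi>0$ on $L_i$ and $\chi=0$ outside their union. Moreover:
\begin{enumerate}
\item if $n\geq 2$, then $L_i\subseteq[\ov a_i,\ov b_{i+1}-1]$ and $P$ is unimodal on $L_i$;
\item each $L_i$ has at least $d$ elements, $a_i'\leq a_i$, and $b_i'\leq b_i$;
\item the reflection $j\mapsto rd-n-j$ preserves $P$ and maps $L_i$ onto $L_{r-n-i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove the existence of the intervals and (1) by induction on $n$.
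If $n=1$, then $\chi=(-1)^i\binom{r-1}{i}$ on $L_i=[id,id+d-1]$.
Let $n\geq 2$.
By \eqref{EqDifferences}, the function $(-1)^i\chi$ is strictly increasing on $[\ov a_i-1,\ov b_i]$ for $0\leq i\leq r-n+1$, and $\chi$ has a constant value $v_i$ on $[\ov b_i,\ov a_{i+1}-1]$ for $0\leq i\leq r-n$.
Since $\chi$ has finite support, it has as many sign changes as $v_0,\ldots,v_{r-n}$.
Its generating polynomial is divisible by $(1-t)^{r-n}$, so by Descartes' rule there are at least $r-n$ sign changes.
As $v_0>0$, we get $(-1)^iv_i>0$ for all $i$.
The assertions follow, because a strictly monotone function vanishes at most once.

For (2) we use induction on $r$.
When $r=n$, the interval $L_0=[0,n(d-1)]$ has at least $d$ elements.
Suppose that every $L_i$ has at least $d$ elements.
By \eqref{EqDifferences}, $\chi'$ has sign $(-1)^i$ on $[a_i,a_i+d-1]$ and sign $(-1)^{r-n+1}$ on $[b_{r-n}+1,b_{r-n}+d]$.
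These $r-n+2$ intervals must lie in $L_0',\ldots,L'_{r-n+1}$ respectively.
Hence every $L_i'$ has at least $d$ elements, and $a_i\in L_i'$.
Also $(-1)^i\chi'(b_i+1)<0$, so $b_i'\leq b_i$.

Finally, (3) follows from $\chi(rd-n-j)=(-1)^{r-n}\chi(j)$.
\end{proof}

One expects $H_i$ to live in the degrees belonging to $L_i$. We measure the deviation as follows.

\begin{definition}
An integer $w\geq 1$ is a \textbf{margin} for $r$ if, for all $1\leq n\leq r$ and $0\leq i\leq r-n$, we have $[H_i]_j=0$ unless $a_i-w<j<b_i+w$.
\end{definition}

\begin{notation}\label{NotationAsymptotic}
In the asymptotic statements of Sections \ref{SectionPreliminaries} and \ref{SectionProof}, the number of forms is fixed, and their degrees run through a sequence along which $d\rightarrow\infty$ and $d_k=d+o(d)$ for all $k$.
Assertions are made for all but finitely many members of the sequence.
The letters $c,C$ denote positive constants, which may change from line to line.
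All estimates are uniform in the field and in the subspaces involved.
\end{notation}

\begin{lemma}\label{LemmaSize}
Let $2\leq n\leq r$.
\begin{enumerate}
\item Uniformly in $j$ we have $\chi(j)=O(d^{n-1})$, $\ov\chi(j)=O(d^{n-2})$, and $\varphi(j)=\chi(j)+o(d^{n-1})$.
\item For every $\eta>0$ there is $c>0$ such that $P\geq cd^{n-1}$ on $[a_i+\eta d,b_i-\eta d]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The three functions are supported on an interval $[0,O(d)]$.
So (1) follows from the formula $\varphi(j)=\sum_{A\subseteq[1,r]}(-1)^{|A|}\dim S_{j-\sum_{k\in A}d_k}$ and its analogues for $\chi$ and $\ov\chi$.

On a block $[kd,kd+d-1]$ with $0\leq k<r$, the function $\chi$ is a polynomial of degree $n-1$ with leading coefficient $\pm\binom{r-1}{k}/(n-1)!$.
We may assume that $\eta\leq 1/2$ and that the interval in (2) is nonempty.
Each of $[a_i,a_i+\eta d]$ and $[b_i-\eta d,b_i]$ contains an arithmetic progression with $n$ terms and step $h=\lfloor\eta d/3n\rfloor$ lying in one block.
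The $(n-1)$-st difference of $\chi$ along it has absolute value at least $h^{n-1}$, so $P\geq(h/2)^{n-1}$ at one of its terms.
Now (2) follows from unimodality.
\end{proof}

To reach a logarithmic window we must treat subspaces of small dimension and of small codimension on an equal footing.

\begin{definition}
Let $U$ be a subspace of a finite-dimensional vector space $V\neq 0$.
The \textbf{density} of $U$ is $u=\dim U/\dim V$, and its \textbf{odds} are
$$
\omega(U)=\frac{u}{1-u}=\frac{\dim U}{\dim V/U}\in\mathbb{R}_{\geq 0}\cup\{\infty\}.
$$
The annihilator $U^\perp\subseteq V^*$ has $\omega(U^\perp)=1/\omega(U)$.
\end{definition}

\begin{remark}\label{RemarkAverage}
Consider a weighted average of densities that all have odds at least $\lambda$.
Suppose that terms of total weight at least $\theta$ have odds at least $(1+x)\lambda$, where $0\leq x\leq 1$.
Then the average has odds at least $(1+\theta x/2)\lambda$.
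Indeed, if the density $u$ has odds $\lambda$, then the density with odds $(1+x)\lambda$ is $u+\frac{xu(1-u)}{1+xu}$, which lies between $u+\frac x2u(1-u)$ and $u+xu(1-u)$.
By the symmetry $u\mapsto 1-u$, the same statement holds for the reciprocals of the odds.
\end{remark}

\begin{lemma}\label{LemmaLex}
If $V\subseteq S_a$ and $b\geq 4n(a+1)$, then $\omega(S_{b-a}V)\geq 2\,\omega(V)$.
\end{lemma}

\begin{proof}
Assume $V\neq 0$, and let $u$ and $v$ be the densities of $V$ and $S_{b-a}V$.
It suffices to prove $1-v\leq(1-u)/2$, which we do by induction on $n$.
We may assume $V\neq S_a$, so $n\geq 2$ and $a\geq 1$.
By Macaulay's theorem we may also assume that $V$ is spanned by a lexicographic segment.
Let $T=\Bbbk[x_2,\ldots,x_n]$, and let $i$ be the least exponent of $x_1$ in a monomial of $V$.

If $i=0$, then $S/(V)$ agrees in degrees $\geq a$ with $T/(V\cap T)$, and $V\cap T\neq 0$.
The claim follows by induction, because $\dim T_j/\dim S_j=\frac{n-1}{j+n-1}$ decreases with $j$.

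Let $i\geq 1$.
Since $V\subseteq(x_1^i)$, it misses the $i$ largest of the $a+1$ summands of $S_a=\bigoplus_k x_1^kT_{a-k}$, and so $1-u\geq\frac{i}{a+1}$.
On the other hand $S_{b-a}V$ contains $[(x_1^{i+1})]_b$, whence
$1-v\leq(i+1)\frac{n-1}{b+n-1}\leq\frac{2in}{b}\leq\frac{i}{2(a+1)}$.
\end{proof}

\section{Proof of the main result}\label{SectionProof}

The first lemma slices a subspace along the powers of $\ell$.
For $M=S$, part (1) is the stability property \cite[Proposition 2.17]{G98} on which \cite[Lemma 3.3]{CS18} is based.
We need it for modules, together with a dual version.

\begin{lemma}\label{LemmaSlices}
Let $M$ be a graded $S$-module of finite length and $U\subseteq[M]_j$ a subspace.
Extend scalars to $\Bbbk(t_1,\ldots,t_n)$.
\begin{enumerate}
\item For $a\leq j$ let $U_a\subseteq[M/\ell M]_a$ be the image of $\{v\in[M]_a:\ell^{j-a}v\in U\}$, and let $U_{j+1}=S_1U_j$.
Then $S_1U_a\subseteq U_{a+1}$ for $a\leq j$.
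If $\ell$ is injective on $[M]_a$ for all $a\leq j$, then
$$
\dim U=\sum_{a\leq j}\dim U_a\qquad\mbox{and}\qquad \dim S_1U\geq\dim U+\dim U_{j+1}.
$$
\item For $a\geq j$ let $U^a=\ell^{a-j}U\cap(0:_M\ell)$.
Then $S_1U^a\subseteq U^{a+1}$, and
$$
\dim U=\sum_{a\geq j}\dim U^a\qquad\mbox{and}\qquad \dim S_1U\geq\dim U-\dim U^j.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The derivations $\partial_k=\partial/\partial t_k$ act on the extended module, and they preserve $U$ because it is defined over $\Bbbk$.

(1) If $\ell^hv\in U$ with $h\geq 1$, differentiation gives $\ell^{h-1}(hx_kv+\ell\partial_kv)\in U$.
Hence $x_kU_a\subseteq U_{a+1}$.
Let $W_a=\{v\in[M]_a:\ell^{j-a}v\in U\}$.
The kernel of $W_a\rightarrow U_a$ is $\ell W_{a-1}$, which gives the formula for $\dim U$.
The kernel of the surjection $S_1U\rightarrow U_{j+1}$ contains $\ell U$, which gives the inequality.

(2) If $u\in U$ and $\ell^{h+1}u=0$, then $(h+1)x_k\ell^hu=-\ell^{h+1}\partial_ku$.
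This element lies in $\ell^{h+1}U$ and is killed by $\ell$, so $x_kU^a\subseteq U^{a+1}$.
The rest follows from $\dim U^{j+h}=\dim\ell^hU-\dim\ell^{h+1}U$.
\end{proof}

We deduce that every subspace of $H_i$ grows at least as fast as $H_i$ is expected to, up to a shift by the margin.
This is a linear analogue of the normalized matching property of ranked posets, and the inductive step is reminiscent of Harper's product theorem \cite{H74}.
Even for $i=0$, the induction passes through the higher homology.

\begin{prop}\label{PropositionGrowth}
Let $w$ be a margin for $r$, and let $1\leq n\leq r$.
If $U\subseteq[H_i]_j$ is a subspace, $h\geq 0$, and both $j+w$ and $j+w+h$ belong to $L_i$, then
$$
\dim S_hU\geq\frac{P(j+w+h)}{P(j+w)}\dim U.
$$
\end{prop}

\begin{proof}
It is enough to treat $h=1$.
Set $q=j+w$, so that $q,q+1\in L_i$.
We use induction on $n$, for all fields simultaneously.
If $n=1$, then $P(q+1)=P(q)$, and $x_1$ is injective on $[H_i]_j$ by Proposition \ref{PropositionKoszul}(4).

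Let $n\geq 2$, and apply Lemma \ref{LemmaSlices} to $M=H_i$.
By Lemma \ref{LemmaIntervals}(1), the integer $q+1$ lies in $\ov L_i$, in $\ov L_{i+1}$, or between the two.

Suppose first that $q+1<\ov a_{i+1}$.
Then $\ov H_{i+1}$ vanishes in degrees $\leq j+1$, so $\ell$ is injective on $[H_i]_a$ for all $a\leq j$ by Proposition \ref{PropositionKoszul}(2).
If $q+1>\ov b_i$, then $P(q+1)=P(q)$ and we are done.
Otherwise $[a_i,q+1]\subseteq\ov L_i$.
The spaces $U_a$ lie in $H_i/\ell H_i\subseteq\ov H_i$, and they vanish unless $a+w>a_i$.
By induction,
$$
\dim U_a\leq\frac{\ov P(a+w)}{\ov P(q+1)}\dim U_{j+1}\qquad\mbox{for } a_i-w<a\leq j.
$$
The numerators add up to $P(q)-P(a_i)\leq P(q)$, and $\ov P(q+1)=P(q+1)-P(q)$.
Summing over $a$, we obtain
$$
\dim S_1U-\dim U\geq\dim U_{j+1}\geq\frac{P(q+1)-P(q)}{P(q)}\dim U.
$$

Suppose now that $q+1\geq\ov a_{i+1}$, so that $[q+1,b_i+1]\subseteq\ov L_{i+1}$.
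For $a\leq b_i-w$ we have $[H_{i+1}]_{a+1}=0$.
In these degrees the connecting map of Proposition \ref{PropositionKoszul}(2), which is $S$-linear, identifies $[\ov H_{i+1}]_{a+1}$ with $[0:_{H_i}\ell]_a$.
By induction,
$$
\dim U^a\geq\frac{\ov P(a+w+1)}{\ov P(q+1)}\dim U^j\qquad\mbox{for } j\leq a\leq b_i-w.
$$
This time the numerators add up to $(-1)^i\big(\chi(q)-\chi(b_i+1)\big)\geq P(q)$, and $\ov P(q+1)=P(q)-P(q+1)$.
Summing over $a$, we obtain
$$
\dim U-\dim S_1U\leq\dim U^j\leq\frac{P(q)-P(q+1)}{P(q)}\dim U,
$$
which is again the desired inequality.
\end{proof}

The next lemma is the key step.
It shows that an element in the kernel of a generic form produces, $\delta$ degrees later, a chain of $\delta$ subspaces, each at least as large as the space generated by the previous one.
Such chains resemble the generalized Wong sequences of \cite{IKQS15}, and the case $\delta=0$ is the usual first-order deformation argument, cf. \cite{HL87}.
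The operators in \eqref{EqVectorField} are the vertical vector fields on the universal hypersurface, familiar from \cite{V96}.

\begin{lemma}\label{LemmaChain}
Let $M$ be a graded $S$-module of finite length.
Let $f$ be a form of degree $e\geq 1$ whose coefficients are indeterminates over $\Bbbk$.
Extend scalars to the field they generate, and set $Z=0:_Mf$.
For all $p\in\mathbb{Z}$ and $\delta\geq 0$ there are subspaces $W_0,\ldots,W_{\delta+1}\subseteq[M]_p$ such that
$$
S_\delta[Z]_{p-\delta}\subseteq W_0\qquad\mbox{and}\qquad S_eW_k\subseteq fW_{k+1}\quad\mbox{for }0\leq k\leq\delta.
$$
\end{lemma}

\begin{proof}
For a monomial $g$ of degree $e$, let $\partial_g$ be the derivative with respect to the coefficient of $g$ in $f$.
These operators act on the extended module, commute with each other and with the variables, and satisfy $\partial_g(fv)=gv+f\partial_gv$.
Let $Z_j^{l}\subseteq[M]_j$ be the span, over the extended field, of all $\partial_{g_1}\cdots\partial_{g_m}z$ with $z\in[Z]_j$ and $0\leq m\leq l$.
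In particular $Z_j^l=0$ for $l<0$.
We claim that
\begin{equation}\label{EqDerivatives}
S_eZ_j^l\subseteq fZ_j^{l+1}+S_{e-1}Z_{j+1}^{l-1}.
\end{equation}

Let $z\in[Z]_j$, so that $f\partial_gz=-gz$ for every $g$.
If $x,y$ are variables and $\nu$ is a monomial of degree $e-1$, it follows that
\begin{equation}\label{EqVectorField}
x\,\partial_{y\nu}z-y\,\partial_{x\nu}z\in[Z]_{j+1}.
\end{equation}
Let $g_0,\ldots,g_m$ be monomials of degree $e$, with $m\leq l$.
Apply $m-1$ derivatives to \eqref{EqVectorField} and multiply by a monomial of degree $e-1$.
We see that the class of $g_0\,\partial_{g_1}\cdots\partial_{g_m}z$ modulo $S_{e-1}Z_{j+1}^{l-1}$ does not change when a variable of $g_0$ is exchanged with a variable of some $g_k$.
After $e$ such exchanges, we see that it does not change when $g_0$ and $g_k$ are interchanged.
Therefore, modulo $S_{e-1}Z_{j+1}^{l-1}$,
\begin{eqnarray*}
0=\partial_{g_0}\cdots\partial_{g_m}(fz)&=&f\,\partial_{g_0}\cdots\partial_{g_m}z+\sum_{k=0}^m g_k\,\partial_{g_0}\cdots\widehat{\partial_{g_k}}\cdots\partial_{g_m}z\\
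&\equiv& f\,\partial_{g_0}\cdots\partial_{g_m}z+(m+1)\,g_0\,\partial_{g_1}\cdots\partial_{g_m}z.
\end{eqnarray*}
Dividing by $m+1$ proves \eqref{EqDerivatives}.

Now set $W_k=\sum_{h\geq 0}S_hZ_{p-h}^{k-\delta+h}$.
The summand of $W_0$ with $h=\delta$ is $S_\delta[Z]_{p-\delta}$.
Let $k\leq\delta$. By \eqref{EqDerivatives},
$$
S_{e+h}Z_{p-h}^{k-\delta+h}\subseteq fW_{k+1}+S_{e+h-1}Z_{p-h+1}^{k-\delta+h-1}.
$$
The last term vanishes for $h=0$.
By induction on $h$, the left side lies in $fW_{k+1}$ for every $h\geq 0$.
\end{proof}

\begin{example}
The last term of \eqref{EqDerivatives}, which is the source of the window in the Main Theorem, cannot be omitted.
Let $M=\Bbbk[x,y,z]/(x^3,y^3,z^3,xyz)$ and $e=1$.
Then $[Z]_2\neq 0$, see \cite{BK07}.
Without that term, the space $U=\bigcup_lZ_2^l$ would satisfy $S_1U\subseteq fU$, hence $\dim S_1U<\dim U$.
But the divisibility graph on the monomials of $[M]_2$ and $[M]_3$ is a 12-cycle.
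Passing to initial monomials shows that $\dim S_1U\geq\dim U$ for all $U\subseteq[M]_2$.
\end{example}

For the rest of the section we use Notation \ref{NotationAsymptotic}.
Combining the last two results locates all of the Koszul homology.

\begin{thm}\label{TheoremKoszul}
For every $r\geq 1$, the least margin for $r$ is $o(d)$.
\end{thm}

\begin{proof}
When $n=1$ or $n=r$, the required vanishing follows from Proposition \ref{PropositionKoszul}, since $\sigma=o(d)$.
In particular the theorem holds for $r=1$.
Suppose that $w=o(d)$ is a margin for $r$.
It remains to bound the support of the modules $H_i'$ for $2\leq n\leq r$.
Let $f=f_{r+1}$, of degree $e=d_{r+1}$, have indeterminate coefficients.
Fix $\eta>0$ and set $\delta=\lceil\eta d\rceil$.
We claim that, for $0\leq i\leq r-n$,
\begin{equation}\label{EqInjective}
f\mbox{ is injective on }[H_i]_j\mbox{ whenever }j+e\leq b_i'-w-2\delta.
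\end{equation}

Suppose instead that $Z=0:_{H_i}f$ is nonzero in such a degree $j$, and set $p=j+\delta$ and $q=p+w$.
Then $j+w>a_i\geq a_i'$ and $q+e\leq b_i'-\delta\leq b_i$.
Thus $[j+w,q+e]\subseteq L_i$ and $q+d\in[a_i'+\delta,b_i'-\delta]$.
By \eqref{EqDifferences} and Lemma \ref{LemmaSize},
$$
P(q+e)-P(q)=P'(q+d)+o(d^{n-1})\geq cd^{n-1}.
$$
Since $P(q)=O(d^{n-1})$, Proposition \ref{PropositionGrowth} gives $\dim S_eU\geq(1+c)\dim U$ for all $U\subseteq[H_i]_p$.
It also gives $S_\delta[Z]_j\neq 0$.
The subspaces of Lemma \ref{LemmaChain} therefore satisfy $W_0\neq 0$ and $\dim W_{k+1}\geq(1+c)\dim W_k$.
So $(1+c)^{\eta d}\leq\dim[H_i]_p=O(d^{n-1})$, which is false for large $d$.
This proves \eqref{EqInjective}.

Now use Proposition \ref{PropositionKoszul}(3).
The module $H_i/fH_i$ vanishes in degrees $\leq a_i'-w$.
By \eqref{EqInjective}, the module $(0:_{H_{i-1}}f)(-e)$ vanishes in degrees $\leq b'_{i-1}-w-2\delta$.
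Hence $[H_i']_j=0$ for $j\leq a_i'-w-2\delta-2$ and all $i$.
By Proposition \ref{PropositionKoszul}(1) and Lemma \ref{LemmaIntervals}(3), we also get $[H_i']_j=0$ for $j\geq b_i'+2\delta+o(d)$.
So the least margin for $r+1$ is at most $2\eta d+o(d)$, and $\eta$ was arbitrary.
\end{proof}

This already gives the Main Theorem with $o(d)$ in place of $C\log d$.
To shrink the window we repeat the last step with a strict growth inequality.
From now on we consider $r+1$ forms, with $r\geq n\geq 3$.
We write
$$
B=H_0=S/(f_1,\ldots,f_r),\qquad \ov B=B/\ell B,\qquad f=f_{r+1},\qquad e=d_{r+1}.
$$
We let $D$ be the least $j\geq 0$ with $\varphi'(j)\leq 0$, and we fix a margin $w=o(d)$ for $r$.

\begin{lemma}\label{LemmaLocation}
We have $D=b_0'+o(d)$, and there is a constant $0<\eta<1$ such that
$$
\eta d\leq b_0'-d\leq\ov b_0-\eta d\qquad\mbox{and}\qquad b_0'\leq b_0-\eta d.
$$
\end{lemma}

\begin{proof}
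We use Lemma \ref{LemmaSize} repeatedly.
For every small $\zeta>0$, the function $\varphi'$ is positive on $[0,d-1]$ and on $[\zeta d,b_0'-\zeta d]$, and it is negative at $a_1'+\lceil\zeta d\rceil$.
Hence $D=b_0'+o(d)$.

We have $\chi'(d-1)=\dim S_{d-1}$ and $\chi'(b_0'+1)\leq 0$, and the increments of $\chi'$ are $O(d^{n-2})$.
So $b_0'-d\geq cd$.
Since $b_0'\leq b_0$, it follows that $\chi(b_0')>\chi(b_0'-d)\geq cd^{n-1}$.
The bound on increments now gives $b_0-b_0'\geq cd$.

Finally, suppose that $\ov b_0<b_0'-d+\eta d$ with $\eta\leq 1/4$, and consider
$$
0<\chi'(b_0')=\sum_{j=b_0'-d+1}^{b_0'}\ov\chi(j).
$$
The terms with $j\leq\ov b_0$ contribute at most $C\eta d^{n-1}$.
The others are nonpositive, because $b_0'<\ov b_1$.
Those with $j\in[b_0'-d/2,b_0']\subseteq\ov L_1$ contribute at most $-cd^{n-1}$.
Here $c$ and $C$ do not depend on $\eta$, so we reach a contradiction when $\eta$ is small.
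\end{proof}

\begin{prop}\label{PropositionStrict}
There is $c>0$ such that $\omega(S_eU)\geq(1+c)\,\omega(U)$ for every subspace $U\subseteq[B]_p$ with $p+e\in\{D-1,D\}$.
\end{prop}

\begin{proof}
We first show that the odds hardly decrease away from the ends of $L_0$.
Fix $\zeta>0$, let $\zeta d\leq a\leq b\leq b_0-\zeta d$, and let $V\subseteq[B]_a$ and $W=S_{b-a}V$.
The annihilators satisfy $S_{b-a}W^\perp\subseteq V^\perp$ in $B^\vee\cong H_{r-n}(rd-n+\sigma)$.
Applying Proposition \ref{PropositionGrowth} to $H_0$ and to $H_{r-n}$, and using Lemma \ref{LemmaIntervals}(3), we get
$$
\dim W\geq\frac{P(b+w)}{P(a+w)}\dim V,\qquad
\dim V^\perp\geq\frac{P(a-w-\sigma)}{P(b-w-\sigma)}\dim W^\perp.
$$
By Lemma \ref{LemmaSize} the product of the two fractions tends to 1, uniformly in $a$ and $b$.
Thus
\begin{equation}\label{EqWeak}
\omega(S_{b-a}V)\geq(1-o(1))\,\omega(V).
\end{equation}
As $n-1\geq 2$, the same holds in $\ov B$ for $\zeta d\leq a\leq b\leq\ov b_0-\zeta d$.

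Take $\eta$ as in Lemma \ref{LemmaLocation} and set $k=\lfloor\eta d/2\rfloor$.
Since $p=b_0'-d+o(d)$, we have
$$
k<d,\qquad k\leq p,\qquad p+k\leq\ov b_0-\eta d/3,\qquad p+e\leq b_0-\eta d/2.
$$
We claim that
\begin{equation}\label{EqGain}
\omega(S_1V)\geq(1+c/d)\,\omega(V)\qquad\mbox{for all }V\subseteq[B]_q\mbox{ with }p\leq q<p+k.
\end{equation}

The modules $\ov H_i$ with $i\geq 1$ vanish in degrees $\leq p+k$.
So $\ell$ is injective on $[B]_a$ for $a\leq q$, and $\dim[\ov B]_{q+1}=\ov\varphi(q+1)\geq cd^{n-2}$.
Let $V_a\subseteq[\ov B]_a$, $0\leq a\leq q+1$, be the slices of Lemma \ref{LemmaSlices}(1), and set $k_0=\lfloor k/4n\rfloor-1$.
By \eqref{EqWeak} for $\ov B$, there is $\lambda=(1+o(1))\,\omega(V_{q+1})$ such that
$$
\omega(V_a)\leq\lambda\qquad\mbox{for }k_0\leq a\leq q.
$$
Since $\ov B$ agrees with $\ov S$ in degrees $\leq k$, Lemma \ref{LemmaLex} gives
$$
\omega(V_a)\leq\omega(V_k)/2\leq\lambda/2\qquad\mbox{for }0\leq a\leq k_0.
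$$
The density of $V$ is the average of the densities of $V_0,\ldots,V_q$, with weights $\dim[\ov B]_a/\dim[B]_q$.
The terms with $a\leq k_0$ have total weight at least $\dim S_{k_0}/\dim S_q$, which is bounded below by a constant $0<\theta\leq 1$.
Remark \ref{RemarkAverage}, applied to reciprocals, gives $\lambda\geq(1+\theta/2)\,\omega(V)$.
Hence
$$
\omega(V_{q+1})\geq(1+\theta/4)\,\omega(V).
$$
By Lemma \ref{LemmaSlices}(1), the density of $S_1V$ is at least a weighted average of those of $V$ and $V_{q+1}$, in which $V_{q+1}$ has weight $\dim[\ov B]_{q+1}/\dim[B]_{q+1}\geq c/d$.
A second application of Remark \ref{RemarkAverage} proves \eqref{EqGain}.

Apply \eqref{EqGain} $k$ times, and then \eqref{EqWeak} from degree $p+k$ to degree $p+e$.
We obtain $\omega(S_eU)\geq(1-o(1))(1+ck/d)\,\omega(U)$, and $k/d$ tends to $\eta/2>0$.
\end{proof}

\begin{thm}\label{TheoremMainInBody}
There is $C>0$ such that $[H_i']_j=0$ for $i\geq 1$ and $j<D-C\log d$, and $[H_0']_j=0$ for $j>D+C\log d$.
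\end{thm}

\begin{proof}
By Lemma \ref{LemmaLocation}, the modules $H_i$ with $i\geq 1$ vanish in degrees $\leq D$.
In these degrees, therefore, $H_i'=0$ for $i\geq 2$, $H_1'=(0:_Bf)(-e)$, and
\begin{equation}\label{EqDimensions}
\dim[B]_j-\dim[B]_{j-e}=\varphi'(j).
\end{equation}
Let $N=\dim S_D=O(d^{n-1})$.
A nonzero proper subspace of a vector space of dimension at most $N$ has odds between $1/N$ and $N$.

Set $p=D-1-e$, and suppose that $Z=0:_Bf$ is nonzero in degree $p-\delta$, where $\delta\geq 0$.
Let $W_0,\ldots,W_{\delta+1}\subseteq[B]_p$ be given by Lemma \ref{LemmaChain}.
By Proposition \ref{PropositionGrowth} we have $W_0\neq 0$.
Now $\dim W_{k+1}\geq\dim S_eW_k$, while $\dim[B]_p<\dim[B]_{p+e}$ by \eqref{EqDimensions}.
So Proposition \ref{PropositionStrict} gives
$$
\omega(W_{k+1})\geq\omega(S_eW_k)\geq(1+c)\,\omega(W_k).
$$
The subspace $S_eW_\delta\subseteq f[B]_p$ of $[B]_{p+e}$ is proper.
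Hence $(1+c)^{\delta+1}\leq N^2$, that is, $\delta=O(\log d)$.
This proves the first assertion.

For the second we argue in $B^\vee$.
Given $W\subseteq[B]_D^*$, the subspace $U=(S_eW)^\perp$ of $[B]_{D-e}$ satisfies $S_eU\subseteq W^\perp$.
Proposition \ref{PropositionStrict} gives $\omega(W^\perp)\geq(1+c)\,\omega(U)$, or equivalently
$$
\omega(S_eW)\geq(1+c)\,\omega(W).
$$
Suppose that $H_0'=B/fB$ is nonzero in degree $D+\delta$, where $\delta\geq 0$.
Then $Z=0:_{B^\vee}f=(B/fB)^\vee$ satisfies $S_\delta[Z]_{-D-\delta}\neq 0$, because $B/fB$ is generated in degree 0.
In particular $f:[B]_D^*\rightarrow[B]_{D-e}^*$ is not injective.
By \eqref{EqDimensions} its source is no larger than its target, so it is not surjective either.
Apply Lemma \ref{LemmaChain} to $B^\vee$ in degree $-D$.
The argument of the previous paragraph gives $(1+c)^{\delta+1}\leq N^2$ again, so $\delta=O(\log d)$.
\end{proof}

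\begin{proof}[Proof of the Main Theorem]
The case $n\leq 2$ is contained in \cite{F85}, so let $r>n\geq 3$.
We prove the following stronger statement for the homology of the $r$ given forms: there are $\varepsilon,C>0$ such that, whenever $d\geq 2$ and $d_r\leq(1+\varepsilon)d$,
\begin{equation}\label{EqFinal}
\begin{aligned}
{[H_i]}_j&=0\quad\mbox{for }i\geq 1\mbox{ and }j<D-C\log d,\\
{[H_0]}_j&=0\quad\mbox{for }j>D+C\log d.
\end{aligned}
\end{equation}
This suffices, since $H_0=S/I$ and $\varphi$ is the Euler characteristic.

If there were no such constants, then for each $k\geq 1$ we could choose degrees violating \eqref{EqFinal} with $\varepsilon=1/k$ and $C=k$.
Both $D$ and the offending degree $j$ lie in $[0,2rd]$, so $k\log d\leq 2rd$, and $d\rightarrow\infty$.
This is a sequence as in Notation \ref{NotationAsymptotic}, and it contradicts Theorem \ref{TheoremMainInBody}.
\end{proof}

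\section{Examples}\label{SectionExamples}

In this section $r>n\geq 3$ are fixed, $I$ is as in the Main Theorem, and $d=d_1$.
Implied constants depend only on $n$ and $r$.
We first record what the theorem says about the basic invariants of $S/I$.
For the shape of the Betti table that would follow from the full conjecture, see \cite{MM03,PR09}.

\begin{prop}\label{PropositionInvariants}
The following hold.
\begin{enumerate}
\item $\reg(S/I)=D+O(\log d)$.
\item $\dim_\Bbbk S/I=\sum_{j<D}\varphi(j)+O(d^{n-2}\log^2d)$.
\item There is $C>0$ such that, for $j-i<D-C\log d$, the Betti number $\beta^S_{i,j}(S/I)$ is the number of subsets $A\subseteq[1,r]$ with $|A|=i$ and $\sum_{k\in A}d_k=j$.
\end{enumerate}
\end{prop}

\begin{proof}
The regularity of $S/I$ is its top degree, which gives (1).
The function $\varphi$ has increments $O(d^{n-2})$ and stops being positive at $D$.
Moreover $\HF(S/I;j)\leq\HF(S/I;j-1)+\dim\ov S_j$.
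So both functions are $O(d^{n-2}\log d)$ throughout the window, which gives (2).

For (3), suppose that $H_1$ vanishes in degrees $\leq\tau$.
By Proposition \ref{PropositionKoszul}(3) and Nakayama's lemma, the same is true for every initial subsequence of the forms.
Induction on the number of forms then shows that $[H_q]_j=0$ for $q\geq 1$ and $j\leq\tau+(q-1)d$.
Let $K_\bullet$ be the Koszul complex, and consider the spectral sequence $\Tor^S_p(H_q,\Bbbk)\Rightarrow K_{p+q}\otimes\Bbbk$.
If $j-i\leq\tau-2$, the terms with $q\geq 1$ and $p+q\in\{i-1,i\}$ vanish in degree $j$.
Hence $[\Tor^S_i(S/I,\Bbbk)]_j\cong[K_i\otimes\Bbbk]_j$, and (3) follows from \eqref{EqFinal}.
\end{proof}

\begin{example}
The first case not covered by the theorems of Anick and Stanley is that of six forms of degree $d$ in four variables.
For $2d\leq j<3d$ we have
$$
\varphi(j)=\binom{j+3}{3}-6\binom{j-d+3}{3}+15\binom{j-2d+3}{3}.
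$$
Let $\alpha=2.2407\ldots$ be the root of $5x^3-36x^2+81x-57$ between 2 and 3.
Then $D=\alpha d+O(1)$, and so
$$
\reg(S/I)=\alpha d+O(\log d).
$$
By semicontinuity, this is the least regularity of an Artinian algebra defined by six forms of degree $d$ in four variables.
At the other extreme, the lex-plus-powers ideal $(x_1^d,\ldots,x_4^d,x_1^{d-1}x_2,x_1^{d-1}x_3)$ defines an algebra of regularity $4d-5$.
\end{example}

\begin{example}
For eight forms of degree $d$ in four variables we have $\varphi(2d-2)=d$ and $D=2d-1$.
The conjectured length is $\binom{2d+2}{4}-8\binom{d+2}{4}=(2d^4+d^2+3d)/6$, and we obtain
$$
\dim_\Bbbk S/I=\frac{d^4}{3}+O(d^2\log^2d).
$$
Apart from $\beta_{0,0}=1$ and $\beta_{1,d}=8$, every nonzero entry of the Betti table of $S/I$ lies within $O(\log d)$ rows of row $2d$.
\end{example}

Finally, the result passes to ideals containing a prescribed regular sequence.

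\begin{remark}
Let $R$ be a fixed standard graded complete intersection, or more generally a Cohen-Macaulay algebra, of dimension $n$.
Then $R$ is a finitely generated free module over a linear Noether normalization $S\subseteq R$.
For general forms of $S$, the Koszul homology over $R$ is thus a sum of copies of the $H_i$, shifted by bounded nonnegative amounts.
So it satisfies \eqref{EqFinal} with the same $D$ and a constant $C$ depending on $R$.
By semicontinuity, the same holds for general forms $f_1,\ldots,f_r$ of $R$ with degrees as in the Main Theorem.
Hence the Hilbert series of $R/(f_1,\ldots,f_r)$ agrees with $\HS(R)\prod_k(1-t^{d_k})$ in degrees below $D-C\log d$, and it has no terms above $D+C\log d$.
\end{remark}

\end{document}
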